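\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}

\newcommand{\Rm}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\mN}{\mathcal N}
\newcommand{\mO}{\mathcal O}
\newcommand{\mA}{\mathcal A}
\newcommand{\Sp}{\mathfrak S_p}
\newcommand{\one}{\mathbf 1}

\title{Convergence to Gaussian speckle\\ in a fixed random medium}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
  We study the It\^o--Schr\"odinger model of wave propagation in a
  random medium. It has long been conjectured that the wave field
  becomes a circular complex Gaussian field at long distance, so that
  the intensity is exponentially distributed and the scintillation
  index saturates at one. The proofs known to us treat limits in which
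  the scattering strength tends to zero. We prove the conjecture for a
  fixed medium of arbitrary strength, in every transverse dimension,
  for plane waves and for beams. The medium may be smooth or rough, and
  the von K\'arm\'an model of turbulence is included.

  The main estimate is a Gaussian summation rule for all moments of the
  propagator. It holds with an algebraic rate, uniformly over square
  integrable incident fields and detectors. We obtain it by a Duhamel
  expansion around the ladder pairings, whose Green's operator
  satisfies bounds of $L^1$, $L^2$ and $L^\infty$ type. Dissipation in
  the moment equation takes the place of a small parameter.
\end{abstract}

\paragraph{keywords:} Waves in random media, It\^o--Schr\"odinger
equation, speckle, scintillation, Duhamel expansion, Gaussian pairings

\paragraph{AMS:} 35R60, 60H15, 60F05, 78A48.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
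\section{Introduction}
\label{sec:intro}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

This paper concerns the It\^o--Schr\"odinger equation
\begin{equation}\label{eq:IS}
  du=\frac i2\Delta u\,dz+i\,u\circ dB(z,x),\qquad u(0,x)=\psi(x),
\end{equation}
in which $z\ge0$ is the distance of propagation, $x\in\Rm^d$ with
$d\ge1$ is the transverse variable, and $\circ$ is the Stratonovich
product. The medium $B$ is a real centered Gaussian field with
\[
  \E\{B(z,x)B(z',x')\}=\min(z,z')R(x-x'),\qquad
  R(x)=\int_{\Rm^d}e^{ik\cdot x}\hat R(k)\,dk,
\]
where $\hat R$ is even, non-negative and integrable. We set
$D(x)=R(0)-R(x)$ and assume that, for some $a\in(0,2]$ and some
$\beta\in(0,\frac12)$,
\begin{gather}
  c\min(|x|^a,1)\le D(x)\le C\min(|x|^a,1),\label{eq:H1}\\
  \hat R\ge c\ \mbox{ near }k=0,\qquad
  |\nabla^2R(x)|\le C|x|^{-\beta}\ \mbox{ for }|x|\ge1,\label{eq:H2}
\end{gather}
with $R$ of class $C^2$ in the latter region. To identify the limiting
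covariance we also assume that
\begin{equation}\label{eq:H3}
  D_\infty(x):=\lim_{t\downarrow0}t^{-a}D(tx)\quad\mbox{ exists for all }x.
\end{equation}
Smooth media correspond to $a=2$ and von K\'arm\'an turbulence to
$a=\frac53$; see Lemma \ref{lem:ex} below. The size of $R$ is arbitrary.

The \emph{Gaussian conjecture} states that $u(z,\cdot)$ turns into a
fully developed speckle as $z\to\infty$. This means that it should
become a circular complex Gaussian field, that $|u|^2$ should be
exponentially distributed, and that the scintillation index
$\E|u|^4/(\E|u|^2)^2-1$ should tend to $1$. Our objective is to prove
these statements with $R$ held fixed.

Three scales describe the wave at distance $z$:
\begin{equation}\label{eq:scales}
  \sigma=z^{\frac1a},\qquad L=z\sigma,\qquad
  \mN(z)=(L\sigma)^d=z^{d(1+\frac2a)}.
\end{equation}
They are the spread of the transverse wave numbers, the width of a beam,
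and the number of phase-space cells that the beam occupies. For unit
vectors $\varphi,\psi$ in $L^2(\Rm^d)$, the amplitude
$\langle\varphi,u(z)\rangle$ has variance at most of order
$\mN(z)^{-1}$. We show in Theorem \ref{thm:wick} that any $2p$ such
amplitudes obey the Gaussian summation rule up to an error
$O(z^{-\gamma}\mN(z)^{-p})$ with $\gamma>0$, uniformly in the choice of
the vectors. In Theorem \ref{thm:speckle} we deduce that the field,
observed on the scale $\sigma^{-1}$, converges in law and with all its
moments to a circular Gaussian field. For the plane wave $\psi=1$, for
instance,
\begin{equation}\label{eq:sat}
  \E|u(z,x)|^{2p}=p!+O(z^{-\gamma}),\qquad p=1,2,\ldots,
\end{equation}
where $\gamma$ depends on $p$.

\medskip

Formal derivations of \eqref{eq:sat} by path integrals go back to
\cite{ZKT,Dashen}. Equation \eqref{eq:IS} and its moment equations were
put on a rigorous footing in \cite{DP}. That paper also exhibits the
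spot-dancing limit, in which the field is far from Gaussian. The
long-distance problem for a fixed medium was taken up in \cite{FPS},
where the stationary moment equations are solved under a hypothesis of
asymptotic decorrelation of the field; the approach to equilibrium is
not proved there.

Rigorous Gaussian limits have been obtained in weak-coupling regimes.
The fourth moment is analyzed in the scintillation regime in
\cite{GS14,GS16}, and Gaussian limits for the phase-compensated wave
function are derived in \cite{BKR,GK}. The closest work to ours is that
of Bal and Nair \cite{BN1}, who prove convergence of all moments and
convergence to speckle in the scintillation regime; see \cite{BN2} for
media that are not white in $z$. In all these limits the scattering
strength tends to zero, and the number of mean free paths stays bounded
or grows slowly. They do not cover a fixed $R$, for which we know of no
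earlier proof, even for the fourth moment.

Our use of Duhamel's formula and pairings parallels the method of Bal \cite{Bal} for parabolic
equations with a Stratonovich potential. There, moments are expanded by
Duhamel's formula and sorted by Gaussian pairings. Each pairing is
estimated using only $L^1$, $L^2$ and $L^\infty$ bounds on the
unperturbed Green's function, and the smallness of time-ordered
integrals compensates for the number of pairings. The Schr\"odinger
kernel has no $L^1$ bound. We first sum the \emph{ladder}
pairings, which connect each factor $u$ to one fixed factor $\bar u$,
and regard their sum as the unperturbed Green's operator. It does satisfy
the three bounds, provided that we use the trace, Hilbert--Schmidt and
operator norms (section \ref{sec:ladder}). A balance between pairings
and time-ordered integrals similar to that in \cite{Bal} controls the small
scales of the medium (section \ref{sec:conv}).

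The Duhamel series alone gives constants that grow exponentially in $z$.
The additional ingredient is Theorem \ref{thm:L2}, which shows that the
part of a moment that survives the dissipation has to follow one of the
ladders. In its proof, the comparison of a damped flow with the undamped
one is borrowed from control theory \cite{Haraux}. Estimating moment
operators in the operator norm over Hilbert--Schmidt kernels is familiar
from the theory of tensor product expanders \cite{HH}. We do not optimize
the exponents $\gamma$, and we do not treat media of infinite variance,
such as Kolmogorov turbulence without an outer scale.

Throughout, $f\lesssim g$ means $f\le Cg$. The constants $C,c,\gamma>0$
may depend on $d$, $R$ and the order of the moments, but not on $z$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Duhamel solutions and moment equations}
\label{sec:duhamel}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

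Let $S(t)=e^{it\Delta/2}$. Passing to the It\^o form of \eqref{eq:IS}
adds the drift $-\frac12R(0)u$. The solution is thus the series
\begin{equation}\label{eq:series}
  u(z)=e^{-\frac12R(0)z}\sum_{n\ge0}i^n\!\!\!
  \int\limits_{0<z_1<\cdots<z_n<z}\!\!\!
  S(z-z_n)\,dB(z_n)\cdots S(z_2-z_1)\,dB(z_1)\,S(z_1)\psi
\end{equation}
of iterated It\^o integrals, where $dB$ acts by multiplication. We
decompose $dB$ into its Fourier modes $e_k(x)=e^{ik\cdot x}$. The
Galilean identity
$S(t)(e_kf)(x)=e^{ik\cdot x-it|k|^2/2}(S(t)f)(x-tk)$ gives
\begin{equation}\label{eq:gal}
  \big(S(z-z_n)e_{k_n}\cdots e_{k_1}S(z_1)\psi\big)(x)
  =e^{i\vartheta+iK\cdot x}\,(S(z)\psi)(x-b),
\end{equation}
where $K=\sum k_j$, $b=\sum(z-z_j)k_j$, and the real phase $\vartheta$
does not depend on $x$ or $\psi$.

By the It\^o isometry, the $n$th integral in \eqref{eq:series} has mean
square norm $(R(0)z)^n\|\psi\|^2/n!$ in $L^2(\Rm^d)$. If $\psi$ is the
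Fourier transform of a finite measure, the same bound holds at each
point $x$, with the total variation of the measure in place of
$\|\psi\|$. Recall that an element $F$ of the $n$th Wiener chaos, with
values in a Hilbert space, satisfies \cite{Janson}
\begin{equation}\label{eq:hyper}
  \|F\|_{L^m(\Omega)}\le(m-1)^{\frac n2}\|F\|_{L^2(\Omega)},\qquad m\ge2 .
\end{equation}
In both cases the series therefore converges in every $L^m(\Omega)$. Let
$u_\xi$ be the solution with $\psi=e_\xi$. From \eqref{eq:gal} and the
It\^o isometry, summing an exponential series, we find
\begin{equation}\label{eq:cov}
  \begin{split}
  \E\{u_\xi(z,x)\overline{u_{\xi'}(z,x')}\}
  &=\exp\Big(i\xi\cdot x-i\xi'\cdot x'-\frac{iz}2(|\xi|^2-|\xi'|^2)\Big)\\
  &\quad\times\exp\Big(-\int_0^zD\big(x-x'-s(\xi-\xi')\big)\,ds\Big).
  \end{split}
\end{equation}

\paragraph{Moment equations.}
Let $u_1,\ldots,u_p$ and $u'_1,\ldots,u'_{p'}$ be solutions in the same
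medium with square integrable incident fields $\psi_j$ and $\psi'_l$.
Write $X=(x_1,\ldots,x_p)$ and $Y=(y_1,\ldots,y_{p'})$, and set
\[
  \mu(z,X,Y)=\E\Big\{\prod_{j}u_j(z,x_j)\prod_l\overline{u'_l(z,y_l)}\Big\}.
\]
It\^o's formula gives the well-known closed equation \cite{DP}
\begin{equation}\label{eq:mom}
  \mu(z)=\Phi_z\mu(0),\qquad \Phi_z=e^{z(iH-V)}
  \ \mbox{ on }L^2(\Rm^{(p+p')d}),
\end{equation}
where
\begin{equation}\label{eq:V}
  H=\frac12(\Delta_X-\Delta_Y),\qquad
  V(X,Y)=\frac12\int\hat R(k)
  \Big|\sum_je^{ik\cdot x_j}-\sum_le^{ik\cdot y_l}\Big|^2dk.
\end{equation}
The potential $V$ is bounded and non-negative. Thus $\Phi_z$ is a
contraction, and
\begin{equation}\label{eq:diss}
  \|g\|^2-\|\Phi_sg\|^2=2\int_0^s\|V^{\frac12}\Phi_\tau g\|^2\,d\tau .
\end{equation}

When $p=p'$, we view $\rho\in L^2(\Rm^{2pd})$ as the kernel of an
operator on $L^2(\Rm^{pd})$. We write $\|\rho\|_1$, $\|\rho\|_2$ and
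$\|\rho\|_\infty$ for its trace, Hilbert--Schmidt and operator norms, so
that $\|\rho\|_\infty\le\|\rho\|_2\le\|\rho\|_1$ and $\|\rho\|_2$ is the
$L^2$ norm of the kernel. For a bounded map $T$ on $L^2(\Rm^{2pd})$, we
denote the induced norms by $\|T\|_{i\to j}$. Duality gives
\begin{equation}\label{eq:dual}
  \|T\|_{2\to\infty}=\|T^*\|_{1\to2},\qquad
  \|T\|_{1\to\infty}=\|T^*\|_{1\to\infty}.
\end{equation}
Complex conjugation of kernels preserves the three norms and transforms
$\Phi_z$ into $\Phi_z^*$. Hence $\Phi_z$ and $\Phi_z^*$ satisfy the same
bounds.

\begin{lemma}\label{lem:contr}
  For $p=p'$, the map $\Phi_z$ is a contraction for each of the norms
  $\|\cdot\|_1$, $\|\cdot\|_2$ and $\|\cdot\|_\infty$.
\end{lemma}
\begin{proof}
  The map $e^{itH}$ is a conjugation by a unitary operator. Since
  \[
    e^{-tV(X,Y)}=\E\big\{e^{i\sum_jB(t,x_j)}e^{-i\sum_lB(t,y_l)}\big\},
  \]
  multiplication by $e^{-tV}$ is an average of such conjugations. Both
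  maps are thus contractions for the three norms. We conclude by
  Trotter's product formula in $L^2$ and by lower semicontinuity of the
  norms under $L^2$ convergence.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Ladder pairings and their Green's operator}
\label{sec:ladder}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

In this section $p=p'$. For $h\in\Rm^{pd}$ let $D_p(h)=\sum_jD(h_j)$,
which is comparable to $\min(|h|^a,1)$. To a permutation $\pi\in\Sp$ we
associate
\[
  h^\pi=(x_j-y_{\pi(j)})_{1\le j\le p},\qquad
  \Lambda^\pi_t=e^{t(iH-D_p(h^\pi))},\qquad W^\pi=V-D_p(h^\pi).
\]
When $p=1$ we have $V=D(x-y)$. So $\Lambda_t^\pi$ is a tensor product of
$p$ propagators of second moments, acting in the pairs
$(x_j,y_{\pi(j)})$. The Gaussian summation rule amounts to replacing
$\Phi_z$ by $\sum_\pi\Lambda^\pi_z$.

Since $W^\pi$ is bounded, Duhamel's formula gives, for $0\le t\le T$,
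\begin{align}
  \Lambda^\pi_T-\Phi_{T-t}\Lambda^\pi_t
  &=\int_t^T\Phi_{T-\tau}W^\pi\Lambda^\pi_\tau\,d\tau,\label{eq:D1}\\
  \Lambda^\pi_T-\Lambda^\pi_{T-t}\Phi_t
  &=\int_0^t\Lambda^\pi_{T-\tau}W^\pi\Phi_\tau\,d\tau.\label{eq:D2}
\end{align}

A permutation of the variables $Y$ multiplies the operator $\rho$ on the
right by a unitary operator, and so preserves the three norms. It is
therefore enough to estimate $\Lambda^\pi$ for $\pi=\mathrm{id}$, in
which case we drop the index. Let $n=pd$, $r=\frac12(X+Y)$, $h=X-Y$, and
\[
  \chi_\rho(q,h)=\int_{\Rm^n}e^{-iq\cdot r}
  \rho\Big(r+\frac h2,r-\frac h2\Big)dr .
\]
This is the trace of $\rho$ against a unitary Weyl operator, and
$(2\pi)^n\rho$ is the integral of $\chi_\rho$ against the inverse Weyl
operators. Therefore
\begin{equation}\label{eq:weyl}
  \|\chi_\rho\|_{L^\infty}\le\|\rho\|_1,\qquad
  \|\chi_\rho\|_{L^2}=(2\pi)^{\frac n2}\|\rho\|_2,\qquad
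  \|\rho\|_\infty\le(2\pi)^{-n}\|\chi_\rho\|_{L^1}.
\end{equation}
In these variables $iH=-q\cdot\nabla_h$, so that
\begin{equation}\label{eq:ladder}
  \chi_{\Lambda_t\rho}(q,h)=M_t(q,h)\chi_\rho(q,h-tq),\qquad
  M_t(q,h)=e^{-\int_0^tD_p(h-sq)\,ds}.
\end{equation}
We have $|h-sq|\ge\frac16(|h|+t|q|)$ for $s\le\frac t4$ if
$t|q|\le2|h|$, and for $\frac{3t}4\le s\le t$ otherwise. Hence
\begin{equation}\label{eq:M}
  M_t(q,h)\le\exp\Big(-ct\min\big((|h|+t|q|)^a,1\big)\Big).
\end{equation}

\begin{lemma}\label{lem:green}
  For $t\ge1$ and $\pi\in\Sp$, we have
  \begin{align}
    \|\Lambda^\pi_t\|_{1\to2}&\lesssim\mN(t)^{-\frac p2},\label{eq:G1}\\
    \|W^\pi\Lambda^\pi_t\|_{1\to\infty}+\|\Lambda^\pi_tW^\pi\|_{1\to\infty}
    &\lesssim t^{-1}\mN(t)^{-p},\label{eq:G2}\\
    \|W^\pi\Lambda^\pi_t\|_{2\to2}+\|\Lambda^\pi_tW^\pi\|_{2\to2}
    &\lesssim t^{-1-\beta}.\label{eq:G3}
  \end{align}
\end{lemma}
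\begin{proof}
  The bounds for $\Lambda_tW$ follow from those for $W\Lambda_t$ by
  duality and complex conjugation. Let $\mO=\{|h|+t|q|\le1\}$ and split
  $\Lambda_t\rho=f+f'$, where $\chi_f=\one_\mO\chi_{\Lambda_t\rho}$. By
  \eqref{eq:M}, $\|f'\|_2\le e^{-ct}\|\rho\|_2$. Since $W$ is bounded,
  the contribution of $f'$ to each of the three estimates is
  exponentially small. On $\mO$, \eqref{eq:M} and scaling give
  \begin{equation}\label{eq:Mint}
    \int_\mO M_t^2\lesssim\mN(t)^{-p},\qquad
    \int_\mO|h|^aM_t\lesssim t^{-1}\mN(t)^{-p},\qquad
    \sup_\mO|h|^aM_t\lesssim t^{-1}.
  \end{equation}
  The first bound and \eqref{eq:weyl} prove \eqref{eq:G1}.

  Expanding the square in \eqref{eq:V}, we obtain
  $W=\sum_{j<l}W_{jl}$ with
  \begin{align*}
    W_{jl}&=R(x_j-x_l)-R(x_j-y_l)-R(y_j-x_l)+R(y_j-y_l)\\
    &=4\int\hat R(k)\sin\frac{k\cdot h_j}2\,\sin\frac{k\cdot h_l}2\;
      e^{ik\cdot(r_j-r_l)}\,dk .
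  \end{align*}
  The integral of the modulus of the last integrand is at most
  $D(h_j)+D(h_l)\lesssim|h|^a$. Multiplication by $e^{ik\cdot(r_j-r_l)}$
  translates $\chi_f$ in the variable $q$. Hence
  \[
    \|Wf\|_\infty\lesssim\int|h|^a|\chi_f|\,dq\,dh
    \le\|\rho\|_1\int_\mO|h|^aM_t,
  \]
  which proves \eqref{eq:G2}.

  Finally, $W_{jl}$ is a mixed second difference of $R$. For $|h|\le1$
  and $|r_j-r_l|\ge2$, assumption \eqref{eq:H2} bounds it by
  $C|h|^2|r_j-r_l|^{-\beta}$. Together with $|W_{jl}|\lesssim|h|^a$,
  this gives
  \[
    |W_{jl}|\lesssim|h|^a|r_j-r_l|^{-\beta}\qquad\mbox{for }|h|\le1.
  \]
  Hardy's inequality
  $\||x|^{-\beta}g\|\lesssim\|(-\Delta)^{\beta/2}g\|$ holds in
  $L^2(\Rm^d)$ for $\beta<\frac d2$ \cite{Herbst}. We apply it in the
  variable $r_j$ and use that $|q|\le t^{-1}$ on $\mO$. This yields
  $\|Wf\|_2\lesssim t^{-\beta}\||h|^a\chi_f\|_{L^2}$, and
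  \eqref{eq:G3} follows from the last bound in \eqref{eq:Mint}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The Gaussian summation rule}
\label{sec:wick}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

By \eqref{eq:G3}, a state that has followed a ladder for a long distance
keeps following it. We now show that every state that is not dissipated
is close to a sum of such states. We need to know where $V$ is small, and
that the free flow cannot carry a state from one ladder to another.

\begin{lemma}\label{lem:geom}
  If $p\ne p'$, then $\inf V>0$. If $p=p'$, then for every $j$,
  \begin{equation}\label{eq:geom}
    \min_l\min(|x_j-y_l|,1)^{4p}\lesssim V(X,Y).
  \end{equation}
\end{lemma}
\begin{proof}
  Suppose that $V\to0$ along a sequence of configurations. After
  extracting a subsequence, the difference of any two of the $p+p'$
  points either converges or tends to infinity. This splits the points
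  into clusters. Since $R$ vanishes at infinity, the limit of $V$ is the
  sum of the potentials \eqref{eq:V} of the limiting clusters, and each
  of these must vanish. By \eqref{eq:H2}, the trigonometric sum of each
  cluster then vanishes near $k=0$. Each cluster thus contains as many
  points $x_j$ as points $y_l$, and $p=p'$.

  Now let $p=p'$ and let $\hat R\ge c$ on $\{|k|\le k_0\}$. Choose a
  Schwartz function $g\ge0$ with $g(0)=1$ whose Fourier transform is
  non-negative and supported in $\{|k|\le k_0/(p+1)\}$; the square of a
  suitable band-limited function will do. Then $g\le1$ and
  $1-g(x)\ge c\min(|x|^2,1)$. The function
  \[
    f(x)=g(x-x_j)\prod_{l=1}^p\big(1-g(x-y_l)\big)
  \]
  is non-negative, vanishes at every $y_l$, has $L^2$ norm at most
  $\|g\|$, and has its Fourier transform supported in $\{|k|\le k_0\}$.
  By Fourier inversion and the Cauchy--Schwarz inequality,
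  \[
    \prod_l\big(1-g(x_j-y_l)\big)=f(x_j)
    \le\sum_if(x_i)-\sum_lf(y_l)\lesssim V(X,Y)^{\frac12}.
  \]
  This implies \eqref{eq:geom}.
\end{proof}

\begin{lemma}\label{lem:unc}
  Let $\ell=x_j-y_l$ and $\ell'=x_j-y_{l'}$ with $l\ne l'$, or let
  $\ell=\ell'=x_i-x_j$ with $i\ne j$. Then
  \[
    \big\|\one_{\{|\ell|\le\eps\}}\,e^{itH}\,
    \one_{\{|\ell'|\le\eps'\}}\big\|_{2\to2}
    \lesssim\Big(\frac{\eps\eps'}{|t|}\Big)^{\frac12}.
  \]
\end{lemma}
\begin{proof}
  We may replace $\ell$ and $\ell'$ by their first components.
  Conjugation by $e^{itH}$ sends $x_j$ to $x_j-it\nabla_{x_j}$ and $y_l$
  to $y_l+it\nabla_{y_l}$. The operators $e^{-itH}\ell e^{itH}$ and
  $\ell'$ are thus linear in positions and momenta, and their commutator
  is $-i\kappa t$, with $\kappa=1$ in the first case and $\kappa=2$ in
  the second. By the Stone--von Neumann theorem, the pair is unitarily
  equivalent to a direct sum of copies of $(-i\kappa t\partial_s,s)$ on
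  $L^2(\Rm)$. For the latter pair, the product of the two projections
  has Hilbert--Schmidt norm $(2\eps\eps'/\pi\kappa|t|)^{1/2}$.
\end{proof}

\begin{theorem}\label{thm:L2}
  Assume \eqref{eq:H1} and \eqref{eq:H2}, and let $p=p'$. There is
  $\gamma_0>0$ such that
  \begin{equation}\label{eq:L2}
    \Big\|\Phi_z-\sum_{\pi\in\Sp}\Lambda_z^\pi\Big\|_{2\to2}
    \lesssim z^{-\gamma_0},\qquad z\ge1 .
  \end{equation}
\end{theorem}
\begin{proof}
  All norms in this proof are $L^2$ norms. Set
  \[
    \nu=1+\frac2a\ge2,\qquad s=z^{\frac1{3+4p\nu}},\qquad \eps=s^{-\nu}.
  \]
  We may assume that $z$ is so large that $3\le s\le z/2$. Let $\|f\|=1$.
  The function $\|\Phi_tf\|^2$ is non-increasing, so there is
  $t\in[0,\frac z2]$ such that $g=\Phi_tf$ satisfies
  \[
    \|g\|^2-\|\Phi_sg\|^2\le\delta:=\frac{2s}z .
  \]
  Since $V$ is bounded, Duhamel's formula and \eqref{eq:diss} give
  \begin{equation}\label{eq:free}
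    \|\Phi_\tau g-e^{i\tau H}g\|\le\int_0^\tau\|V\Phi_{\tau'}g\|\,d\tau'
    \lesssim(\tau\delta)^{\frac12},\qquad 0\le\tau\le s.
  \end{equation}
  Using \eqref{eq:diss} once more, we get
  \begin{equation}\label{eq:obs}
    \int_0^3\|V^{\frac12}e^{i\tau H}g\|^2\,d\tau\lesssim\delta .
  \end{equation}

  \emph{Decomposition of $g$.} Let $\Gamma_\pi$ be the set where
  $|x_j-y_{\pi(j)}|\le\eps$ for all $j$, and let
  $P^\pi(\tau)=e^{-i\tau H}\one_{\Gamma_\pi}e^{i\tau H}$. If
  $V<c\eps^{4p}$ with $c$ small, then by \eqref{eq:geom} every $x_j$ lies
  within distance $\eps$ of some $y_l$. If in addition the mutual
  distances of the $x_j$ exceed $2\eps$, then $(X,Y)$ belongs to exactly
  one set $\Gamma_\pi$. Therefore
  \begin{equation}\label{eq:part}
    \Big|1-\sum_\pi\one_{\Gamma_\pi}\Big|^2\lesssim\eps^{-4p}V
    +\sum_{i<j}\one_{\{|x_i-x_j|\le2\eps\}}.
  \end{equation}
  Consider the map
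  $T:g\mapsto(\one_{\{|x_i-x_j|\le2\eps\}}e^{i\tau H}g)_{0\le\tau\le3}$.
  By Lemma \ref{lem:unc}, $TT^*$ has an operator-valued kernel of norm at
  most $C\eps|\tau-\tau'|^{-1/2}$. Schur's test gives
  $\|T\|^2\lesssim\eps$. With \eqref{eq:obs} and \eqref{eq:part}, this
  shows that
  \[
    \int_0^3\Big\|g-\sum_\pi P^\pi(\tau)g\Big\|^2d\tau
    \lesssim\delta\eps^{-4p}+\eps\lesssim s^{-2}.
  \]
  We pick $\tau_1\in[0,1]$ and $\tau_2\in[2,3]$ at which the integrand is
  $O(s^{-2})$. For $\pi\ne\pi'$, Lemma \ref{lem:unc} gives
  $\|P^\pi(\tau_1)P^{\pi'}(\tau_2)\|\lesssim\eps$. Hence
  \begin{equation}\label{eq:dec}
    g=\sum_{\pi,\pi'}P^\pi(\tau_1)P^{\pi'}(\tau_2)g+O(s^{-1})
     =\sum_\pi Q^\pi g+O(s^{-1}),
  \end{equation}
  where $Q^\pi=P^\pi(\tau_1)P^\pi(\tau_2)$.

  \emph{Action of the ladders on $g$.} Fix $\pi$ and use the variables
  $(q,h)$ of section \ref{sec:ladder} attached to $\pi$. In these
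  variables $h^\pi(\tau):=e^{-i\tau H}h^\pi e^{i\tau H}$ is
  multiplication by $h+\tau q$. All these operators commute, so $Q^\pi$
  is an orthogonal projection. By \eqref{eq:ladder},
  \[
    \Lambda^\pi_s=e^{isH}m^\pi,\qquad
    m^\pi=\exp\Big(-\int_0^sD_p(h+\tau q)\,d\tau\Big)=M_s(-q,h).
  \]
  On the range of $Q^\pi$ we have $|h+\tau_iq|\lesssim\eps$ for $i=1,2$,
  and hence $|h+\tau q|\lesssim s\eps$ for $0\le\tau\le s$. It follows that
  \[
    \|(1-m^\pi)Q^\pi\|\lesssim s(s\eps)^a=s^{-1}.
  \]
  By \eqref{eq:M}, we have $m^\pi\le e^{-cs}$ where $|h+2q|>1$. For
  $\pi'\ne\pi$, Lemma \ref{lem:unc} then gives
  \[
    \|m^\pi Q^{\pi'}\|\le e^{-cs}
    +\big\|\one_{\{|h^\pi(2)|\le1\}}P^{\pi'}(\tau_1)\big\|
    \lesssim e^{-cs}+\eps^{\frac12}\lesssim s^{-1}.
  \]
  These two bounds and \eqref{eq:dec} show that
  $g=\sum_\pi m^\pi g+O(s^{-1})$. We apply $e^{isH}$ and use
  \eqref{eq:free}, in which $(s\delta)^{1/2}\lesssim s^{-1}$. The result is
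  \begin{equation}\label{eq:key}
    \Phi_sg=\sum_\pi\Lambda_s^\pi g+O(s^{-1}).
  \end{equation}

  \emph{Extension to the whole interval.} By \eqref{eq:key},
  \eqref{eq:D1} and \eqref{eq:G3},
  \[
    \Phi_zf=\Phi_{z-t-s}\Phi_sg
    =\sum_\pi\Lambda^\pi_{z-t}\Phi_tf+O(s^{-\beta}).
  \]
  Since $z-t\ge\frac z2$, \eqref{eq:D2} and \eqref{eq:G3} give
  $\Lambda^\pi_{z-t}\Phi_tf=\Lambda^\pi_zf+O(z^{-\beta})$. None of the
  constants depends on $f$. This proves \eqref{eq:L2} with
  $\gamma_0=\beta/(3+4p\nu)$.
\end{proof}

The error in \eqref{eq:L2} is much larger than the moments of interest,
which are of order $\mN(z)^{-p}$. It turns into a relative error once it
is combined with the bounds in trace norm.

\begin{theorem}\label{thm:wick}
  Assume \eqref{eq:H1} and \eqref{eq:H2}. Let
  $\varphi_j,\psi_j,\varphi'_l,\psi'_l$ be unit vectors in $L^2(\Rm^d)$,
  which may depend on $z$. Let $u_j$ and $u'_l$ solve \eqref{eq:IS} with
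  incident fields $\psi_j$ and $\psi'_l$, and set
  $A_j=\langle\varphi_j,u_j(z)\rangle$ and
  $A'_l=\langle\varphi'_l,u'_l(z)\rangle$. Then, for $z\ge1$,
  \begin{gather}
    \Big|\E\Big\{\prod_{j=1}^pA_j\prod_{l=1}^p\overline{A'_l}\Big\}
    -\sum_{\pi\in\Sp}\prod_{j=1}^p\E\{A_j\overline{A'_{\pi(j)}}\}\Big|
    \le Cz^{-\gamma}\mN(z)^{-p},\label{eq:wick}\\
    \Big|\E\Big\{\prod_{j=1}^pA_j\prod_{l=1}^{p'}\overline{A'_l}\Big\}\Big|
    \le e^{-cz}\quad(p\ne p'),\qquad
    \E|A_1|^{2p}\le C\mN(z)^{-p}.\label{eq:mombd}
  \end{gather}
  The positive constants $C,c,\gamma$ depend only on $d$, $R$, $p$ and $p'$.
\end{theorem}
\begin{proof}
  Let $\rho=\prod_j\psi_j(x_j)\prod_l\overline{\psi'_l(y_l)}$, and define
  $\rho'$ in the same way from the vectors $\varphi_j,\varphi'_l$. By
  \eqref{eq:mom}, the joint moment equals
  $\langle\rho',\Phi_z\rho\rangle$. The first bound in \eqref{eq:mombd}
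  thus follows from Lemma \ref{lem:geom}.

  Let $p=p'$. The kernels $\rho$ and $\rho'$ have rank one and trace
  norm one, and
  $\langle\rho',\Lambda^\pi_z\rho\rangle
  =\prod_j\E\{A_j\overline{A'_{\pi(j)}}\}$. So it suffices to prove that
  \begin{equation}\label{eq:goal}
    \|\Phi_z\|_{1\to\infty}\lesssim\mN(z)^{-p},\qquad
    \Big\|\Phi_z-\sum_\pi\Lambda_z^\pi\Big\|_{1\to\infty}
    \lesssim z^{-\gamma}\mN(z)^{-p},
  \end{equation}
  and we may assume that $z$ is large.

  In $\Phi_{2z}=\Phi_z\Phi_z$, we apply Theorem \ref{thm:L2} to the left
  factor. By Lemma \ref{lem:contr} and \eqref{eq:G1},
  \[
    \|\Phi_{2z}\|_{1\to2}\lesssim\mN(z)^{-\frac p2}
    +z^{-\gamma_0}\|\Phi_z\|_{1\to2}.
  \]
  The function $F(z)=\mN(z)^{p/2}\|\Phi_z\|_{1\to2}$ is bounded on
  bounded intervals, and satisfies $F(2z)\le C+\frac12F(z)$ for large
  $z$. It is therefore bounded. With \eqref{eq:dual}, we obtain
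  \begin{equation}\label{eq:ultra}
    \|\Phi_z\|_{1\to2}+\|\Phi_z\|_{2\to\infty}\lesssim\mN(z)^{-\frac p2}.
  \end{equation}
  Writing $\Phi_z=\Phi_{z/2}\Phi_{z/2}$ gives the first bound in
  \eqref{eq:goal}.

  Now let $s=z^{1-\gamma}$ with $\gamma=\gamma_0/(1+pd\nu)$, where
  $\nu=1+\frac2a$ as before. Theorem \ref{thm:L2} and \eqref{eq:ultra} give
  \[
    \Big\|\Phi_z-\sum_\pi\Phi_s\Lambda^\pi_{z-2s}\Phi_s\Big\|_{1\to\infty}
    \lesssim z^{-\gamma_0}\mN(s)^{-p}=z^{-\gamma}\mN(z)^{-p}.
  \]
  It remains to replace the two outer factors. We write
  \[
    \Lambda^\pi_z-\Phi_s\Lambda^\pi_{z-2s}\Phi_s
    =\big(\Lambda^\pi_z-\Phi_s\Lambda^\pi_{z-s}\big)
    +\Phi_s\big(\Lambda^\pi_{z-s}-\Lambda^\pi_{z-2s}\Phi_s\big).
  \]
  By \eqref{eq:D1} and \eqref{eq:D2}, each bracket is an integral over an
  interval of length $s$, in which the ladder runs over a distance at
  least $z-2s\ge\frac z2$. By \eqref{eq:G2} and Lemma \ref{lem:contr},
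  the $1\to\infty$ norm of the right-hand side is at most
  $Csz^{-1}\mN(z)^{-p}=Cz^{-\gamma}\mN(z)^{-p}$. This proves
  \eqref{eq:goal}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Convergence to speckle}
\label{sec:conv}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We turn to point values of the field. With the scales \eqref{eq:scales},
we consider two situations:
\begin{itemize}
\item[(P)] the plane wave $\psi=1$, with $w_z(y)=u(z,y/\sigma)$;
\item[(B)] a beam $\psi\in\mathcal S(\Rm^d)$, with
  $w_z(y)=L^{d/2}u(z,Lx_*+y/\sigma)$ for some $x_*\in\Rm^d$.
\end{itemize}
Neither a point detector nor a plane wave is square integrable, so
Theorem \ref{thm:wick} does not apply directly. Its uniformity is what
allows us to reach both by approximation. From now on, constants may
depend on $\psi$.

\begin{theorem}\label{thm:speckle}
  Assume \eqref{eq:H1} and \eqref{eq:H2}. In cases {\rm(P)} and {\rm(B)},
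  for all $p,p'$ there is $\gamma>0$ such that, uniformly for $y_j,y'_l$
  in a bounded set,
  \begin{equation}\label{eq:wickpt}
    \E\Big\{\prod_{j=1}^pw_z(y_j)\prod_{l=1}^{p'}\overline{w_z(y'_l)}\Big\}
    =\delta_{pp'}\sum_{\pi\in\Sp}\prod_{j=1}^p
    \E\{w_z(y_j)\overline{w_z(y'_{\pi(j)})}\}+O(z^{-\gamma}).
  \end{equation}
  If \eqref{eq:H3} also holds, then $w_z$ converges as $z\to\infty$, in
  law in $C(\Rm^d;\mathbb C)$ and with all its joint moments, to the
  centered circular Gaussian field $w$ with
  $\E\{w(y)\overline{w(y')}\}=\mathcal C(y-y')$, where
  \begin{align*}
    \mathcal C(y)&=e^{-D_\infty(y)}&&\mbox{in case {\rm(P)}},\\
    \mathcal C(y)&=\frac{\|\psi\|^2}{(2\pi)^d}\int_{\Rm^d}
      e^{iq\cdot x_*-\int_0^1D_\infty(y-sq)\,ds}\,dq
      &&\mbox{in case {\rm(B)}}.
  \end{align*}
  In particular, whenever $\mathcal C(0)>0$, the intensity $|w_z(y)|^2$
  converges to an exponential variable and the scintillation index
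  converges to $1$.
\end{theorem}

In case (P), the field is stationary and $\E|u|^2=1$, so
\eqref{eq:wickpt} contains \eqref{eq:sat}.

\begin{proof}
  Let $z\ge1$. In case (P), we extend the field by setting
  $w_z(y,\xi)=u_{\xi/L}(z,y/\sigma)$, so that $w_z(y)=w_z(y,0)$. We
  denote the argument of $w_z$ by $\zeta\in\Rm^n$, with $n=2d$ in case
  (P) and $n=d$ in case (B). All bounds in case (B) are uniform in $x_*$.

  \emph{Smeared fields.} Let $f\in C_c^\infty(\Rm^n)$ be a product of
  functions of one variable and let $w_z(f)=\int fw_z\,d\zeta$. In case
  (B), this is $\langle\varphi,u(z)\rangle$ with
  $\varphi(x)=L^{d/2}\sigma^d\bar f(\sigma(x-Lx_*))$. In case (P), with
  $f=f_1(y)f_2(\xi)$, it is the amplitude associated with the detector
  $\sigma^d\bar f_1(\sigma x)$ and the incident field
  $\int f_2(\xi)e^{i\xi\cdot x/L}d\xi$. In both cases, the product of
  the $L^2$ norms of the detector and the incident field is
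  $C\mN(z)^{1/2}\|f\|_{L^2}$. By Theorem \ref{thm:wick},
  \begin{equation}\label{eq:smear}
    \|w_z(f)\|_{L^m(\Omega)}\lesssim\|f\|_{L^2}\qquad(m<\infty),
  \end{equation}
  and the variables $w_z(f_j)$ satisfy the summation rule in
  \eqref{eq:wickpt} with an error $O(z^{-\gamma}\prod_j\|f_j\|_{L^2})$.

  \emph{Covariances.} Let $D_z(y)=zD(y/\sigma)$. In case (P),
  \eqref{eq:cov} gives
  \begin{equation}\label{eq:covP}
    \begin{split}
    \E\{w_z(y,\xi)\overline{w_z(y',\xi')}\}
    &=\exp\Big(i\frac{\xi\cdot y-\xi'\cdot y'}{L\sigma}
      -iz\frac{|\xi|^2-|\xi'|^2}{2L^2}\Big)\\
    &\quad\times\exp\Big(-\int_0^1D_z\big(y-y'-s(\xi-\xi')\big)ds\Big).
    \end{split}
  \end{equation}
  In case (B), write $\psi=\int\hat\psi(\xi)e_\xi\,d\xi$ and let
  \[
    \mA(q,y)=\int e^{i\eta\cdot y}\,\hat\psi\Big(\eta+\frac q2\Big)
    \overline{\hat\psi\Big(\eta-\frac q2\Big)}\,d\eta .
  \]
  This is a Schwartz function with $\mA(0,0)=(2\pi)^{-d}\|\psi\|^2$.
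  Integrating \eqref{eq:cov} in $\xi$ and $\xi'$, we obtain
  \begin{equation}\label{eq:covB}
    \E\{w_z(y)\overline{w_z(y')}\}
    =\int e^{iq\cdot(x_*+\frac{y+y'}{2L\sigma})}
    \mA\Big(\frac qL,\frac{y-y'-q}\sigma\Big)
    e^{-\int_0^1D_z(y-y'-sq)ds}dq .
  \end{equation}
  As in \eqref{eq:M}, the last factor is at most
  $e^{-c\min(|q|^a,z)}$. For bounded $y,y'$, the integrand is therefore
  $O((1+|q|)^{-N})$ for every $N$, uniformly in $z$; for $|q|>\sigma$ we
  use the decay of $\mA$ together with the factor $e^{-cz}$. Under
  \eqref{eq:H3} we have $D_z\to D_\infty$, and dominated convergence
  shows that the covariance of $w_z(y)$ converges to $\mathcal C$ in both
  cases.

  \emph{Moments in a truncated medium.} Averaging \eqref{eq:H1} over the
  ball of radius $t$ gives
  \begin{equation}\label{eq:tail}
    \int\min(1,t^2|k|^2)\hat R(k)\,dk\lesssim t^a .
  \end{equation}
  We split $B=B'+B''$ into the independent fields whose spectra are the
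  restrictions of $\hat R$ to $|k|\le\sigma$ and to $|k|>\sigma$. By
  \eqref{eq:tail}, $\lambda=\int_{|k|>\sigma}\hat R$ satisfies
  $\lambda z\lesssim1$. Let $u'$, $w'_z$ and $D'_z$ be defined with $B'$
  in place of $B$, with the same scales. From \eqref{eq:series} we see
  that $\E\{u\,|\,B'\}=e^{-\lambda z/2}u'$. By Jensen's inequality,
  $w_z'$ also satisfies \eqref{eq:smear}.

  We have $D'_z\ge D_z-2\lambda z$. By \eqref{eq:tail}, the derivatives
  of $D_z'$ of each order at least two are bounded uniformly in $z$, and
  $|\nabla D'_z(y)|\lesssim|y|$. We may thus differentiate
  \eqref{eq:covP} and \eqref{eq:covB} for $w_z'$ any number of times.
  It follows that $w'_z$ is smooth as a function with values in
  $L^2(\Omega)$, with derivatives bounded on bounded sets uniformly in $z$.

  Fix $m>2$. Let $\kappa\in C_c^\infty(\Rm^n)$ be a product function
  with integral $1$ whose moments of orders $1$ to $N$ vanish, and let
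  $\kappa_j=2^{jn}\kappa(2^j\cdot)$. For a multi-index $|\alpha|\le1$,
  set $Z_j=(w'_z*\partial^\alpha\kappa_j)(0)$. Taylor's formula and
  \eqref{eq:smear} give
  \[
    \|Z_j-\partial^\alpha w'_z(0)\|_{L^2(\Omega)}\lesssim2^{-jN},\qquad
    \|Z_j\|_{L^{2m}(\Omega)}\lesssim2^{j(\frac n2+1)}.
  \]
  By H\"older's inequality,
  \[
    \|Z_{j+1}-Z_j\|_{L^m(\Omega)}\lesssim2^{-\frac{jN}{m-1}+j(\frac n2+1)},
  \]
  which is summable when $N$ is large. So $\partial^\alpha w'_z(0)$ is
  bounded in $L^m(\Omega)$. Let $\omega=1$ in case (P) and
  $\omega=L^{-d/2}$ in case (B). By stationarity in case (P), and because
  $x_*$ is arbitrary in case (B), we have proved that
  \begin{equation}\label{eq:low}
    \sup_x\Big(\|u'(z,x)\|_{L^m(\Omega)}
    +\sigma^{-1}\|\nabla u'(z,x)\|_{L^m(\Omega)}\Big)\lesssim\omega .
  \end{equation}

  \emph{Moments in the full medium.} We substitute $dB=dB'+dB''$ in
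  \eqref{eq:series} and collect the terms with $l$ factors $dB''$. This
  gives $u=e^{-\lambda z/2}\sum_lu^{(l)}$, where, conditionally on $B'$,
  $u^{(l)}(z,x)$ is an $l$-fold It\^o integral with respect to $B''$. Its
  coefficient at the modes $(z_j,k_j)_{j\le l}$ is $i^l$ times the
  Duhamel series for $B'$ with the multipliers $e_{k_j}$ inserted at the
  distances $z_j$. As in \eqref{eq:gal}, this series equals
  \begin{equation}\label{eq:kick}
    e^{i\vartheta+iK\cdot x}\,\tilde u(z,x-b).
  \end{equation}
  Here $\tilde u$ is the solution with incident field $\psi$ in the
  shifted medium $dB'(t,\cdot+b(t))$, where
  $b(t)=\sum_{z_j<t}(t-z_j)k_j$. Since $B'$ is stationary in $x$ and has
  independent increments in $t$, the field $\tilde u$ has the same law
  as $u'$.

  We apply \eqref{eq:hyper} conditionally on $B'$, then the It\^o
  isometry, Minkowski's inequality in $L^{m/2}(\Omega)$, and
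  \eqref{eq:low}. The simplex has volume $z^l/l!$, so that
  \[
    \|u^{(l)}(z,x)\|^2_{L^m(\Omega)}\lesssim
    (m-1)^l\,\frac{(\lambda z)^l}{l!}\,\omega^2 .
  \]
  The square roots of these bounds are summable in $l$, uniformly in $z$.

  Increments are treated in the same way. By \eqref{eq:low}, the
  difference of the values of \eqref{eq:kick} at $x$ and $x'$ has squared
  $L^m(\Omega)$ norm at most
  \[
    C\omega^2\Big(l\sum_{j\le l}\min(1,|k_j|^2|x-x'|^2)
    +\sigma^2|x-x'|^2\Big).
  \]
  For $\sigma|x-x'|\le1$, we use \eqref{eq:tail} and $z=\sigma^a$ to get
  \[
    \|u^{(l)}(z,x)-u^{(l)}(z,x')\|^2_{L^m(\Omega)}\lesssim
    \frac{C^l(1+l^2)}{l!}\,\omega^2\,(\sigma|x-x'|)^a .
  \]
  Summing over $l$, we conclude that, for $|y-y'|\le1$,
  \begin{equation}\label{eq:holder}
    \|w_z(y)\|_{L^m(\Omega)}\lesssim1,\qquad
    \|w_z(y)-w_z(y')\|_{L^m(\Omega)}\lesssim|y-y'|^{\frac a2}.
  \end{equation}

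  \emph{Conclusion.} In case (P), the incident field $e_{\xi/L}$ is a
  multiplier inserted at distance $0$. As in \eqref{eq:kick},
  $|w_z(y,\xi)|$ then has the same law as $|w_z(0)|$. Hence, in both
  cases, $w_z(\zeta)$ and $(w_z*\kappa_j)(\zeta)$ are bounded in every
  $L^m(\Omega)$, uniformly in $z$ and $j$. By \eqref{eq:covP} in case (P)
  and by \eqref{eq:holder} in case (B),
  \[
    \|w_z(\zeta)-(w_z*\kappa_j)(\zeta)\|_{L^2(\Omega)}\lesssim2^{-ja/2}
  \]
  for $\zeta$ in a bounded set. By the Cauchy--Schwarz inequality,
  replacing $w_z$ by $w_z*\kappa_j$ changes each side of
  \eqref{eq:wickpt} by $O(2^{-ja/2})$. For the smeared field, the
  summation rule holds with an error $O(2^{jn(p+p')/2}z^{-\gamma})$. We
  choose $2^j$ comparable to a small power of $z$ and obtain
  \eqref{eq:wickpt} with a smaller $\gamma$.

  Under \eqref{eq:H3} the covariances converge, so all joint moments
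  converge to those of $w$. A Gaussian law is determined by its moments,
  and hence the finite-dimensional distributions converge. Finally,
  \eqref{eq:holder} with $ma>2d$ and Kolmogorov's criterion show that the
  fields $w_z$ have continuous versions whose laws are tight.
\end{proof}

\paragraph{Examples of media.} It remains to check that the hypotheses
hold for the usual models.

\begin{lemma}\label{lem:ex}
  Conditions \eqref{eq:H1}, \eqref{eq:H2} and \eqref{eq:H3} hold in the
  following cases.
  \begin{itemize}
  \item[(i)] $R\in\mathcal S(\Rm^d)$ and $\hat R(0)>0$. Then $a=2$ and
    $D_\infty(x)=\frac12\int(k\cdot x)^2\hat R(k)\,dk$.
  \item[(ii)] $\hat R(k)=c_0(k_0^2+|k|^2)^{-\frac{d+a}2}$ with
    $c_0,k_0>0$ and $0<a<2$, the von K\'arm\'an spectrum. Then
    $D_\infty(x)=c_1|x|^a$ with $c_1>0$.
  \end{itemize}
\end{lemma}
\begin{proof}
  In both cases $\hat R$ is continuous and positive at the origin. The
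  function $D(x)=\int(1-\cos k\cdot x)\hat R(k)\,dk$ is continuous, is
  positive for $x\ne0$, and tends to $R(0)$ at infinity. So it is enough
  to find the behavior of $D$ at the origin and to bound $\nabla^2R$ at
  infinity. In case (i), the first follows from Taylor's formula and the
  second is clear. In case (ii), $D$ is radial, and by monotone
  convergence
  \[
    t^{-a}D(tx)=c_0\int\frac{1-\cos k\cdot x}
    {(t^2k_0^2+|k|^2)^{\frac{d+a}2}}\,dk
    \ \longrightarrow\ c_0\int\frac{1-\cos k\cdot x}{|k|^{d+a}}\,dk
    =c_1|x|^a .
  \]
  All derivatives of $k_ik_j\hat R(k)$ of order at least two are
  integrable. Therefore $R$ is of class $C^2$ away from the origin, and
  $\nabla^2R$ decays faster than any power.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
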